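\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\wt}{\widetilde}
\newcommand{\mt}{\widetilde M}
\newcommand{\ft}{\widetilde f}
\newcommand{\cW}{\mathcal W}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\cu}{\mathrm{cu}}
\newcommand{\Ws}{W^{\mathrm s}}
\newcommand{\Wu}{W^{\mathrm u}}

\title[Dynamical coherence in the identity class]{Dynamically coherent partially hyperbolic diffeomorphisms homotopic to the identity:\\ the exceptional role of graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

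\begin{abstract}
We prove that a dynamically coherent partially hyperbolic diffeomorphism of a closed $3$-manifold that is homotopic to the identity is a discretized Anosov flow, unless the manifold is a graph manifold. No minimality or recurrence is assumed. The exception is necessary: on infinitely many graph manifolds we construct transitive, volume-preserving, dynamically coherent examples that are isotopic to the identity and have no iterate that is a discretized Anosov flow. The construction also determines, up to powers, which mapping classes of a hyperbolic surface are induced by dynamically coherent partially hyperbolic diffeomorphisms of its unit tangent bundle.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $3$-manifold. A $C^1$ diffeomorphism $f\colon M\to M$ is \emph{partially hyperbolic} if $TM$ is a sum $E^{\mathrm s}\oplus E^{\mathrm c}\oplus E^{\mathrm u}$ of continuous invariant line bundles such that, for some Riemannian metric and at every point,
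\[
\|Df|_{E^{\mathrm s}}\|<\min\{1,\|Df|_{E^{\mathrm c}}\|\}\le\max\{1,\|Df|_{E^{\mathrm c}}\|\}<\|Df|_{E^{\mathrm u}}\|.
\]
It is \emph{dynamically coherent} if it preserves foliations $\cW^{\cs}$ and $\cW^{\cu}$ tangent to $E^{\mathrm c}\oplus E^{\mathrm s}$ and $E^{\mathrm c}\oplus E^{\mathrm u}$. It is a \emph{discretized Anosov flow} if $f(x)=\Phi_{\tau(x)}(x)$ for a topological Anosov flow $\Phi$ and a continuous function $\tau>0$.

Discretized Anosov flows are dynamically coherent and homotopic to the identity. Bonatti, Gogolev and Potrie asked about the converse \cite[Question 2]{BGP}. Barthelm\'e, Fenley, Frankel and Potrie \cite{BFFP} proved it, up to an iterate, when $M$ is Seifert-fibered or hyperbolic. On a general manifold they assumed that $\cW^{\cs}$ and $\cW^{\cu}$ have no proper non-empty closed saturated $f$-invariant subset, and showed that the only other possibility is a \emph{double translation}: both foliations are $\R$-covered and uniform, and the lift $\ft$ of $f$ given by the homotopy translates both leaf spaces. Here we settle the question.

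\subsection{Results}
We call $M$ a \emph{graph manifold} if it has an orientable finite cover that is irreducible and has only Seifert-fibered pieces in its JSJ decomposition. Aspherical Seifert manifolds are included.

\begin{thmintro}\label{t.A}
Let $f\colon M\to M$ be a dynamically coherent partially hyperbolic diffeomorphism of a closed $3$-manifold, homotopic to the identity. Then either
\begin{enumerate}[label=\rm(\roman*)]
\item $f$ is a discretized Anosov flow, or
\item $M$ is a graph manifold and $f$ is a double translation.
\end{enumerate}
\end{thmintro}

This removes the minimality hypothesis from \cite[Theorem C]{BFFP}. It also extends the conclusion known for hyperbolic manifolds to every manifold with a hyperbolic piece, an extension suggested in \cite[\S1.2]{BFFP}.

On a Seifert manifold, case (ii) disappears after passing to an iterate \cite[Theorem A]{BFFP}. This fails for general graph manifolds.

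\begin{thmintro}\label{t.B}
Infinitely many closed graph manifolds carry a $C^\infty$ partially hyperbolic diffeomorphism $f$ that is isotopic to the identity, dynamically coherent, volume-preserving and transitive, and such that no lift of a non-zero iterate of $f$ to a finite cover is a discretized Anosov flow.
\end{thmintro}

The construction also works on the unit tangent bundle of a closed oriented hyperbolic surface $S$. A diffeomorphism of $T^1S$ induces a mapping class of $S$, because $\pi_1(S)$ is the quotient of $\pi_1(T^1S)$ by its center.

\begin{corintro}\label{c.C}
Every product of powers of Dehn twists along disjoint curves of $S$ is induced by a transitive, volume-preserving, dynamically coherent partially hyperbolic diffeomorphism of $T^1S$. Hence a mapping class has a non-zero power induced by a dynamically coherent partially hyperbolic diffeomorphism if and only if it has no pseudo-Anosov component.
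\end{corintro}

The ``only if'' part is the main theorem of \cite{BFFP-inc}.

\subsection{Remarks and references}
Fenley and Potrie showed that partially hyperbolic diffeomorphisms are \emph{collapsed Anosov flows}, in the sense of \cite{BFP}, when $M$ is hyperbolic \cite{FP1}, and when $f$ is chain-transitive and $\pi_1(M)$ has exponential growth \cite{FP2}. In \cite{FP2} they announce joint work with Hammerlindl removing chain-transitivity. Together with \cite{BG}, that work should give another proof of our Theorem~\ref{t.invariance}. We use neither \cite{FP2} nor the announced result. The classification by collapsed Anosov flows does not say which of them are dynamically coherent, which is the issue in the remaining results. Similarly, double translations are constructed in \cite[Appendix B]{BM}, but on hyperbolic manifolds they are necessarily incoherent.

The dynamically coherent examples of \cite{BPP} are neither transitive nor homotopic to the identity. It is noted in \cite{BFP} that all known coherent examples associated with a transitive Anosov flow had a periodic self orbit equivalence. The maps in Corollary~\ref{c.C} are a variant of the examples of \cite{BGP}, whose coherence was left open in \cite[Question 4]{BGP} and \cite[Question 1.8]{BGHP}.

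We do not determine exactly which graph manifolds carry a coherent double translation.

\section{Outline and discussion}

\subsection{Setup}\label{ss.setup}
Until the end of \S\ref{s.translation}, $f$ is as in Theorem~\ref{t.A}, $\pi\colon\mt\to M$ is the universal cover, and $\ft$ is obtained by lifting a homotopy from the identity to $f$. So $\ft$ commutes with the deck transformations and moves points a bounded distance. The words \emph{fixed} and \emph{periodic} refer to $\ft$ unless another map is named. Results of \cite{BFFP} are numbered as in its arXiv version.

If $\pi_1(M)$ is virtually solvable, then $f$ is a discretized Anosov flow \cite[Theorem F.5]{BFFP}. The same holds whenever $\ft$ fixes every center leaf \cite[Propositions 6.5 and G.2]{BFFP}. This last property and alternative (ii) are unchanged by passing to a finite cover. We may therefore adopt the following.

\medskip\noindent
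\textbf{Convention.} In \S\S\ref{s.center}--\ref{s.translation}, $\pi_1(M)$ is not virtually solvable and the three bundles are oriented.
\medskip

We will use the following facts from \cite{BFFP}. These, and our own statements, have symmetric versions obtained by replacing $f$ with $f^{-1}$.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F.taut} $\cW^{\cs}$ has no compact leaf. Its lifted leaves are properly embedded planes, and a transversal in $\mt$ meets each of them at most once (Theorems F.1 and B.1).
\item\label{F.dich} $\ft$ preserves the coorientation of $\wt\cW^{\cs}$. The fixed leaves form a closed $\pi_1(M)$-invariant subset of the leaf space, and each complementary component is an open interval translated by $\ft$. In particular, periodic leaves are fixed. The region between $L$ and $\ft(L)$ lies in a bounded neighborhood of $L$. If no leaf is fixed, then $\cW^{\cs}$ is $\R$-covered and uniform (Corollaries 3.4 and 3.8, Propositions 3.5 and 3.7).
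\item\label{F.bdd} The leafwise distance from $x$ to $\ft(x)$ is uniformly bounded on the fixed leaves (Lemma 3.11 and Remark 3.12).
\item\label{F.per} A leaf accumulated by other fixed leaves contains no periodic point. A fixed leaf without periodic points has trivial or infinite cyclic stabilizer (Lemma 3.13 and Proposition 3.14).
\item\label{F.center} If every center-stable leaf is fixed, then some center leaf is fixed (Propositions 4.4 and B.2).
\item\label{F.min} If both foliations are minimal and all their lifted leaves are fixed, then every center leaf is fixed (Proposition 6.2).
\item\label{F.axis} Let a deck transformation $\delta\ne1$ preserve a center-stable leaf $L$. It acts freely on the stable leaves of $L$. Its \emph{axis} is the set of stable leaves $s$ such that $\delta s$ separates $s$ from $\delta^2s$. The axis is ordered by separation, and is either a line or a union of closed intervals $[s_i^-,s_i^+]$, $i\in\ZZ$, with $s_i^+$ non-separated from $s_{i+1}^-$ (Proposition E.2). In particular, if $s$ and $\delta s$ have a common transversal, then the axis is a line containing $s$.
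\end{enumerate}

By \ref{F.dich}, $\ft$ preserves the three orientations. We denote by $\Lambda^{\cs}$ and $\Lambda^{\cu}$ the compact subsets of $M$ covered by the fixed center-stable and center-unstable leaves. From \ref{F.taut} we get:
\begin{equation}\tag{$\star$}\label{star}
\parbox{.85\textwidth}{Two center leaves of $\mt$ that lie in the same center-unstable leaf and meet a common stable leaf are equal.}
\end{equation}
A \emph{fixed circle} is a compact center leaf of $M$ whose lifts are fixed.

\subsection{Outline of the paper}
In \S\ref{s.center} we show that a center leaf lying in two fixed leaves is periodic as soon as its projection is $f$-periodic. In \S\ref{s.invariance} we apply this to boundary leaves of laminations, and find fixed circles in the complement of suitable laminations. These circles replace the minimality hypothesis.

In \S\ref{s.translation} we exclude translations when $M$ has a hyperbolic piece, using Fenley's description \cite{Fen} of the action on the universal circle.

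The examples are built in \S\ref{s.examples}, which can be read independently. We reglue $T^1S$ along the torus over a short geodesic, so that the fibers on the two sides differ by a multiple of that geodesic. A power of the Dehn twist along the geodesic is then isotopic to the identity. We compose it with the time-one map of the reglued geodesic flow. The main work is to prove coherence.

\section{Center dynamics in fixed leaves}\label{s.center}

For a center leaf $c$ in a center-stable leaf $L\subset\mt$, let $\Ws(c)$ be the union of the stable leaves through $c$. Its complement in $L$ is a disjoint union of closed half-planes, each bounded by a stable leaf in the frontier of $\Ws(c)$. A center leaf that meets such a frontier leaf enters $\Ws(c)$. So if a center leaf $c'\subset L$ misses $\Ws(c)$, exactly one frontier leaf separates $c$ from $c'$. The same holds for $\Wu(c)$.

The first lemma is a form of the graph transform argument of \cite[Lemma 4.5]{BFFP}.

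\begin{lemma}\label{l.axis}
Let $L$ be a center-stable leaf preserved by a deck transformation $\delta\neq1$ and by a lift $h$ of a positive iterate of $f$ that commutes with $\delta$.
\begin{enumerate}[label=\rm(\alph*)]
\item If the axis of $\delta$ is a line, then the union of its leaves is $\Ws(c_0)$ for a center leaf $c_0$ preserved by $\delta$ and $h$.
\item If $c_0\subset L$ is a center leaf preserved by $\delta$ and $h$, then any center leaf that meets $\Ws(c_0)$ meets every stable leaf of $\Ws(c_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The union $U$ of the leaves of the axis $\mathcal A$ is $h$-invariant, and fibers over $\mathcal A$. Take a continuous $\delta$-invariant section $\eta$. The distance along stable leaves between the sections $h^k(\eta)$ and $h^{k+1}(\eta)$ decays exponentially. So they converge uniformly to a section $c_0$ preserved by $\delta$ and $h$.

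Choose $N$ compact center arcs in $U$ whose projections cover the circle $\mathcal A/\langle\delta\rangle$. Their images under $h^k$ have the same property, and their stable distance to $c_0$ tends to zero. Along a subsequence, the projections of the $2N$ endpoints converge in the circle. Away from these limits, $c_0$ is locally a limit of center plaques, so it lies locally in a center leaf. By continuity, $c_0$ lies in a single center leaf. Since $c_0/\langle\delta\rangle$ is a circle, $c_0$ is the whole leaf.

(b) By compactness of $c_0/\langle\delta\rangle$, there is $\varepsilon>0$ such that, if $z\in c_0$ and $y$ is at stable distance less than $\varepsilon$ from $z$, then the center leaf of $y$ meets every stable leaf through the arc $[\delta^{-1}z,\delta z]\subset c_0$. Applying a large power of $h$ and pulling back, we get the same conclusion for every $y\in\Ws(z)$. Now repeat at $\delta^{\pm1}z$, $\delta^{\pm2}z$, and so on.
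\end{proof}

By a \emph{transverse measure} we mean a non-zero holonomy-invariant one. The next argument comes from \cite[Lemma 3.20]{BFFP}.

\begin{lemma}\label{l.measure}
A transverse measure for $\cW^{\cs}$ has no atoms and is not $f$-invariant. The lamination $\Lambda^{\cs}$ carries a continuous leafwise hyperbolic metric.
\end{lemma}

\begin{proof}
An atom would give a compact leaf. If the measure were $f$-invariant, the backward iterates of an unstable arc of positive measure would accumulate on an atom. A transverse measure supported in $\Lambda^{\cs}$ would be $f$-invariant, since a transversal and its $\ft$-image meet the same fixed leaves. So there is none. By Candel's theorem \cite{Can}, a compact surface lamination with no transverse measure carries a continuous leafwise hyperbolic metric.
\end{proof}

The proof of the next proposition opposes coarse contraction to coarse expansion, an idea from \cite{BFFP,BFFP2}.

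\begin{proposition}\label{p.periodic}
Let $L$ be a fixed center-stable leaf, $F$ a fixed center-unstable leaf, and $c\subset L\cap F$ a center leaf. If $c$ is preserved by $h=\delta\ft^n$, with $\delta\in\pi_1(M)$ and $n>0$, then $c$ is periodic.
\end{proposition}

\begin{proof}
Suppose not. Then $\delta\ne1$ preserves $L$ and $F$, and the leaves $\delta^jc=\ft^{-nj}(c)$ are distinct. By \eqref{star}, no stable leaf meets two of them. Let $s$ be the frontier leaf of $\Ws(c)$ that separates $c$ from $\ft^n(c)$. It is preserved by $h$. By \ref{F.bdd}, $c$ lies in a bounded neighborhood of $s$ in $L$.

We claim that $c$ and $s$ project properly to the annulus $L/\langle\delta\rangle$. For $c$ this holds because a foliation box meets at most one of its translates. If it failed for $s$, then $s$ and $\delta^js$ would meet a common center plaque for some $j\ne0$. By \ref{F.axis} and Lemma~\ref{l.axis}(a), $s$ would lie in the open set $\Ws(c_0)$, for a center leaf $c_0$ preserved by $\delta^j$ and $h$. As $s$ is in the frontier of $\Ws(c)$, the leaf $c$ would meet $\Ws(c_0)$. By Lemma~\ref{l.axis}(b) it would meet $s$, which is false.

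Give $L$ the hyperbolic metric of Lemma~\ref{l.measure}. The displacement of $\delta$ is bounded below, so $\delta$ is a hyperbolic isometry. Let $b\colon L\to\R$ be the orthogonal projection to its invariant geodesic, parametrized so that $b\circ\delta=b+1$. The function $b$ is Lipschitz, and its gradient tends to zero far from that geodesic. By \ref{F.bdd}, there is a closed neighborhood $B$ of the geodesic, of finite radius, such that
\begin{equation}\label{e.drift}
b(h(p))\ge b(p)+\tfrac12\qquad\text{for all }p\in L\smallsetminus B.
\end{equation}
By the claim, $c\cap B$ and $s\cap B$ are compact.

Take a compact arc $\sigma\subset s$ whose interior contains $s\cap B$ and the fixed point of the contraction $h|_s$. Every forward $h$-orbit in $s$ enters $\sigma$, and $b$ increases along it until then. So $b$ is bounded above on $s$, and hence on $c$. By \eqref{e.drift}, $h$ has no fixed point near the ends of $c$, and no forward orbit tends to an end of $c$. Therefore $h$ moves points inward near both ends of $c$.

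The same argument in $F$ shows that $h^{-1}$ moves points inward near both ends of $c$. This is a contradiction.
\end{proof}

\section{Double invariance without minimality}\label{s.invariance}

The goal of this section is the following.

\begin{theorem}\label{t.invariance}
If $\ft$ fixes a leaf of $\wt\cW^{\cs}$ or of $\wt\cW^{\cu}$, then it fixes every center leaf.
\end{theorem}

\subsection{Boundary leaves}
Let $\Lambda\subset\Lambda^{\cs}$ be closed and $\cW^{\cs}$-saturated, with $\emptyset\ne\Lambda\ne M$. A \emph{boundary leaf} is a leaf of $\wt\Lambda=\pi^{-1}(\Lambda)$ that is isolated in $\wt\Lambda$ on at least one side. The first point of $\wt\Lambda$ on a path that starts outside $\wt\Lambda$ lies in a boundary leaf.

Fix a boundary leaf $L$ and such a side. For $x\in L$, let $w(x)\in(0,\infty]$ be the length of the unstable arc from $x$, on that side, to the next point of $\wt\Lambda$. The function $w$ is lower semicontinuous and invariant under the stabilizer of $L$. It satisfies $w\circ\ft\ge\kappa w$ for a constant $\kappa>1$. As in \cite[Proposition 3.15]{BFFP}, we get:

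\begin{lemma}\label{l.absorb}
The set $\{w\ge1\}$ projects to a relatively compact subset of the leaf $\pi(L)$. Every compact subset of $L$ is mapped into $\{w\ge1\}$ by all large powers of $\ft$.
\end{lemma}

\begin{proof}
In a small foliation box of $M$, each plaque that meets $\pi(\{w\ge1\})$ is adjacent to a gap of $\Lambda$ of definite size. So there are finitely many such plaques. The second assertion holds because $w$ has a positive lower bound on compact sets.
\end{proof}

\begin{lemma}\label{l.boundaryperiodic}
A center leaf $c\subset L$ whose center-unstable leaf is fixed is periodic.
\end{lemma}

\begin{proof}
Take $x\in c$. By Lemma~\ref{l.absorb}, there are $n_k\to\infty$ and deck transformations $\delta_k$ preserving $L$ such that $x_k=\delta_k\ft^{n_k}(x)$ converges to some $z\in L$. Let $I$ be the compact interval of center leaves through a short stable arc centered at $z$. For $k$ large and $l$ much larger, $h=\delta_l\delta_k^{-1}\ft^{n_l-n_k}$ sends $x_k$ to $x_l$ and contracts stable arcs strongly. So $h(I)\subset I$.

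The $h$-iterates of the center leaf of $x_k$ converge monotonically to a leaf $c'\in I$ preserved by $h$. They lie in fixed center-unstable leaves, hence so does $c'$. By Proposition~\ref{p.periodic}, $\ft^j(c')=c'$ for some $j>0$. If $c''$ is one of these iterates and is close enough to $c'$, then $c''$ and $\ft^j(c'')$ meet a common stable leaf. They are equal by \eqref{star}. Since $c$ is the image of $c''$ under a map commuting with $\ft$, it is periodic.
\end{proof}

\begin{lemma}\label{l.circle}
If $L$ has no periodic point, then $\pi(L)$ contains a fixed circle.
\end{lemma}

\begin{proof}
If the stabilizer of $L$ were trivial, a power of $\ft$ would map a compact disk containing $\{w\ge1\}$ into itself, and would have a fixed point. So by \ref{F.per} the stabilizer is generated by some $\gamma\ne1$. By Lemma~\ref{l.axis}(a), it suffices to show that the axis of $\gamma$ is a line.

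Suppose that it is a union of intervals indexed by $\ZZ$. Then $\gamma$ shifts the indices non-trivially, and $\ft$ acts on them by a shift because it commutes with $\gamma$. So some $h=\gamma^m\ft^n$ with $n>0$ preserves the non-separated leaves $s=s_0^+$ and $s'=s_1^-$. It fixes points $x\in s$ and $x'\in s'$. The center leaves of $x$ and $x'$ are distinct, since $s$ and $s'$ have no common transversal.

A stable leaf close to both $s$ and $s'$ meets these center leaves at points $y$ and $y'$. The distance from $h^k(y)$ to $h^k(y')$ tends to zero, and the two center leaves are disjoint and closed. So, as in \cite[Lemma 4.7]{BFFP}, $h^k(y)$ leaves every compact subset of $L$. It stays in the open region $\Omega$ between $s$ and $s'$.

By Lemma~\ref{l.absorb}, the sequence $h^k(y)$ is bounded modulo $\gamma$. Hence one foliation box of $L$ meets $\gamma^i\Omega$ for infinitely many $i$. If $i_1<i_2<i_3$ are three of these indices, then both $\gamma^{i_2}s$ and $\gamma^{i_2}s'$ separate $\gamma^{i_1}\Omega$ from $\gamma^{i_3}\Omega$. So both cross the box, and they have a common transversal. This is a contradiction.
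\end{proof}

A minimal set has no isolated leaf, by \ref{F.taut}. So \ref{F.per} and Lemma~\ref{l.circle} give:
\begin{equation}\tag{$\star\star$}\label{starstar}
\parbox{.85\textwidth}{Every minimal set of $\cW^{\cs}$ that is contained in $\Lambda^{\cs}$ and is different from $M$ contains a fixed circle. The same holds for $\cW^{\cu}$.}
\end{equation}

\begin{proposition}\label{p.outside}
Suppose that $\Lambda=\Lambda^{\cs}$ or that $\Lambda^{\cs}=M$. If $\wt\Lambda$ has a boundary leaf $L$ without periodic points, then $M\smallsetminus\Lambda$ contains a fixed circle.
\end{proposition}

\begin{proof}
Lemma~\ref{l.circle} gives a center leaf $c\subset L$ preserved by $\ft$ and by some $\gamma\ne1$. Its center-unstable leaf $F$ is preserved by both. The function $w$ has a positive lower bound on $c$, and $\ft(c)=c$, so $w=\infty$ on $c$. Thus one component $F'$ of $F\smallsetminus c$ satisfies
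\begin{equation}\label{e.free}
F'\cap\Wu(c)\cap\wt\Lambda=\emptyset.
\end{equation}

We claim that $F'\cap\wt\Lambda=\emptyset$. Otherwise $F'$ contains a center leaf $c_1$ that lies in a boundary leaf of $\wt\Lambda$. It is periodic by Lemma~\ref{l.boundaryperiodic}, and it misses $\Wu(c)$ by \eqref{e.free}. The frontier leaf of $\Wu(c)$ that separates $c$ from $c_1$ is then a periodic unstable leaf, so it contains a periodic point $p\in F'$. If $\Lambda^{\cs}=M$, this contradicts \ref{F.per}. If $\Lambda=\Lambda^{\cs}$, then $p\in\wt\Lambda$ by \ref{F.dich}. The center leaf of $p$ enters $F'\cap\Wu(c)$, which contradicts \eqref{e.free}. This proves the claim.

The surface $F/\langle\gamma\rangle$ is a complete open annulus, so $F'$ contains leafwise disks of arbitrarily large radius. Their centers accumulate in $M$ on a leaf of $\Lambda^{\cu}$. This leaf misses $\Lambda$, because a transverse intersection would persist in the disks. For the same reason, the center-unstable leaves that miss $\Lambda$ form a closed set. So some minimal set of $\cW^{\cu}$ lies in $\Lambda^{\cu}\smallsetminus\Lambda$, and \eqref{starstar} applies.
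\end{proof}

\subsection{The dichotomy}

\begin{proposition}\label{p.dichotomy}
Each of $\Lambda^{\cs}$ and $\Lambda^{\cu}$ is either empty or equal to $M$.
\end{proposition}

\begin{proof}
Suppose that $\Lambda=\Lambda^{\cs}$ is neither, and take a boundary leaf $L$. Since $\pi(L)$ is not compact, Lemma~\ref{l.absorb} shows that $w$ is finite somewhere. So an unstable arc with interior outside $\wt\Lambda$ joins $L$ to another boundary leaf $L'$. The leaves through its interior belong to one interval translated by $\ft$.

If $L$ contains a periodic point, then expansion along the unstable leaf of that point shows that the translation is directed away from $L$. The same holds for $L'$. Hence one of $L,L'$ has no periodic point. Proposition~\ref{p.outside} now gives a fixed circle outside $\Lambda^{\cs}$. This is absurd, since the center-stable leaf of a fixed center leaf is fixed.
\end{proof}

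\subsection{Fixing center leaves}

\begin{proof}[Proof of Theorem~\ref{t.invariance}]
By Proposition~\ref{p.dichotomy} and \ref{F.center}, we have $\Lambda^{\cs}=\Lambda^{\cu}=M$. So there are no periodic points, by \ref{F.per}. If both foliations are minimal, we conclude by \ref{F.min}. Otherwise there is a fixed circle, by \eqref{starstar}. Let $\Lambda$ be the closure of the union of the center-stable leaves that contain a fixed circle. Proposition~\ref{p.outside} forces $\Lambda=M$.

Let $c_0$ be a lift of a fixed circle, and $L$ its center-stable leaf. If a center leaf $c$ meets $\Ws(c_0)$, then $c$ and $\ft(c)$ meet a common stable leaf by Lemma~\ref{l.axis}(b). So $c$ is fixed, by \eqref{star}. Suppose that $\Ws(c_0)$ has a frontier leaf $s$. A center leaf that crosses $s$ is fixed, so it crosses the three distinct frontier leaves $s$, $\ft(s)$ and $\ft^2(s)$. One of them then separates the other two, contradicting the connectedness of $\Ws(c_0)$. Thus $\Ws(c_0)=L$, and all center leaves in $L$ are fixed.

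We finish as in \cite[Lemma 6.4]{BFFP}. Let $c$ be any center leaf. Since $\Lambda=M$, it crosses the interior of an unstable arc $\tau$ whose endpoints lie on fixed center leaves. These two leaves are separated by $c$ in their center-unstable leaf, hence also by $\ft(c)$. So $\ft(c)$ meets $\tau$. As $c$ and $\ft(c)$ lie in the same center-stable leaf, they are equal.
\end{proof}

\section{Translations and hyperbolic pieces}\label{s.translation}

\begin{theorem}\label{t.translation}
If $\ft$ fixes no leaf of $\wt\cW^{\cs}$, then $M$ is a graph manifold.
\end{theorem}

Throughout this section $\ft$ fixes no leaf of $\wt\cW^{\cs}$. By \ref{F.dich}, the foliation is uniform and its leaf space $\mathcal L$ is a line. We orient $\mathcal L$ so that $\ft$ moves leaves upward.

\subsection{The universal circle}

\begin{lemma}
The foliation $\cW^{\cs}$ carries a leafwise hyperbolic metric.
\end{lemma}

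\begin{proof}
By Candel's theorem, it suffices to exclude a transverse measure. Such a measure has no atoms. Integrating it gives a continuous, non-decreasing, non-constant function $D\colon\mathcal L\to\R$, and a homomorphism $\phi\colon\pi_1(M)\to\R$, with $D\circ\delta=D+\phi(\delta)$. Some value of $D$ is taken at exactly one leaf. If the image of $\phi$ were discrete, this leaf would project to a closed leaf. So the image is dense.

Put $D'=D\circ\ft$. If $D(L)+\phi(\delta)<D(L')$, then $\delta L<L'$, and so $D'(L)+\phi(\delta)\le D'(L')$. By density, $D'(L')-D'(L)\ge D(L')-D(L)$ for all $L,L'$. Exchanging $L$ and $L'$ gives equality. So the measure is $f$-invariant, contrary to Lemma~\ref{l.measure}.
\end{proof}

The lifted leaves are uniformly properly embedded in $\mt$ \cite[Lemma 4.48]{Cal}. Therefore a map between two leaves that moves points a bounded distance in $\mt$ is a quasi-isometry. These maps identify the circles at infinity of all leaves with a single \emph{universal circle}, on which $\pi_1(M)$ acts. We regard it as the boundary of one leaf $L_0\cong\HH^2$.

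An attracting fixed point $\xi$ of $\gamma\in\pi_1(M)$ is \emph{super-attracting} if there are half-plane neighborhoods $H_i$ shrinking to $\xi$ with the following property: the half-plane spanned by the $\gamma$-image of the ideal arc of $H_i$ lies in $H_i$, at a distance from $\partial H_i$ that tends to infinity. A \emph{super-repelling} point is a super-attracting point of $\gamma^{-1}$.

\begin{theorem}[Fenley {\cite[\S5]{Fen}}]\label{t.fenley}
Consider a cooriented, $\R$-covered, uniform foliation with hyperbolic leaves on a closed orientable $3$-manifold that is hyperbolic or has a hyperbolic JSJ piece. Then some deck transformation acts freely on the leaf space and has exactly four fixed points on the universal circle, alternately super-attracting and super-repelling.
\end{theorem}

This deck transformation is a power of one that represents a regular interior periodic orbit of the regulating pseudo-Anosov flow in the piece. See \cite[Proposition 5.2]{Fen} and the treatment of super-attraction that follows it, and \cite[Lemma 11.5]{FP1} for closed hyperbolic manifolds.

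\subsection{Bounded backward orbits}
The next proof uses a one-sided version of the invariant cores of \cite[\S8]{BFFP}.

\begin{proof}[Proof of Theorem~\ref{t.translation}]
Suppose that $M$ is not a graph manifold. By geometrization, Theorem~\ref{t.fenley} applies and gives a deck transformation $\gamma$. After inverting it if necessary, $\gamma$ moves leaves upward.

Let $J=[L_0,\ft(L_0))\subset\mathcal L$ and fix $L\in J$. Let $m_n$ be the integer for which $g_n=\ft^{-m_n}\gamma^n$ sends $L$ into $J$. Then $m_n\to\infty$, and $m_{n+1}-m_n$ is bounded. We claim that \emph{there is $x\in L$ for which $(g_n(x))_{n\ge0}$ is bounded in $\mt$.}

For $x\in L$, let $z_n(x)$ be a point of $L_0$ nearest to $g_n(x)$ in $\mt$. These two points are a uniformly bounded distance apart. Let $Q\colon L_0\to L_0$ be $\gamma$ followed by a nearest point map. It is a quasi-isometry that induces $\gamma$ on the universal circle. Since $\ft$ moves points a bounded distance and $L_0$ is uniformly properly embedded, there is $C$ such that
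\[
d_{L_0}\bigl(z_{n+1}(x),Q(z_n(x))\bigr)\le C\qquad\text{for all $n$ and $x$.}
\]
After enlarging $C$, we also have $d_{L_0}(z_n(x),z_n(x'))\le C$ whenever $x'$ is close enough to $x$, depending on $n$.

Write $N_C$ for the closed $C$-neighborhood in $L_0$. A quasi-isometry sends each half-plane into a uniformly bounded neighborhood of the half-plane spanned by the image arc. So there are arbitrarily small, pairwise disjoint half-plane neighborhoods $A_1,A_2$ of the attracting points and $R_1,R_2$ of the repelling points with
\[
N_C\bigl(Q(N_C(A_i))\bigr)\subset A_i,\qquad Q^{-1}\bigl(N_C(R_i)\bigr)\subset R_i .
\]
Take a long segment of the geodesic of $L$ that joins the attracting points. If the $R_i$ are small enough, its $z_0$-image starts in $A_1$, ends in $A_2$, and avoids $R_1\cup R_2$.

Let $E_i$ be the set of points $x$ of the segment such that $z_n(x)\in A_i$ for some $n$. By the first inclusion, $E_1$ and $E_2$ are open and disjoint. Both are non-empty, so some point $x$ of the segment is in neither. By the second inclusion, $z_n(x)$ also avoids $R_1\cup R_2$ for all $n$. Suppose that a subsequence $z_{n_k}(x)$ tends to an ideal point $\xi$. Then $\xi$ is not a repelling point, so some $\gamma^N\xi$ is interior to the ideal arc of $A_1$ or $A_2$. But $z_{n_k+N}(x)\to\gamma^N\xi$, contradicting the choice of $x$. This proves the claim.

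Let $\sigma$ be an unstable arc centered at $x$. The arcs $g_n(\sigma)$ stay in a compact subset of $\mt$, and their lengths tend to zero. So the diameters of their projections to $\mathcal L$ tend to zero. The projection of $\sigma$ itself is a neighborhood of $L$.

Now let $\gamma$ act on the circle $\mathcal L/\langle\ft\rangle$. We have shown that every point lies in an open interval whose images under $\gamma^n$ have lengths tending to zero. Finitely many of these intervals cover the circle, and then so do their images. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Make the reductions of \S\ref{ss.setup}. If $\ft$ fixes a leaf of either foliation, then Theorem~\ref{t.invariance} gives (i). Otherwise \ref{F.dich} and Theorem~\ref{t.translation} give (ii).
\end{proof}

\section{Coherent double translations in graph manifolds}\label{s.examples}

\subsection{The construction}
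We combine the regluing of Handel and Thurston \cite{HT} with the twist along a short geodesic of \cite{BGP}.

Let $\alpha_1,\dots,\alpha_k$, $k\geq1$, be disjoint, pairwise non-isotopic, essential simple closed curves on a closed oriented surface $S$ of genus at least two. Fix integers $q_i$ and $n_i$. Give $S$ a hyperbolic metric in which each $\alpha_i$ is a geodesic of length $\ell$, where $\ell$ is small and irrational. By the collar lemma, their $10$-neighborhoods are disjoint embedded annuli.

On such an annulus take positively oriented coordinates $(s,r)\in\R/\ell\ZZ\times(-10,10)$ in which the metric is $\cosh^2r\,ds^2+dr^2$. Let $\theta$ be the angle from $\partial_s$ to a unit vector. We call the unit tangent bundle of the annulus a \emph{collar}. On it the geodesic vector field is
\[
X=\frac{\cos\theta}{\cosh r}\,\partial_s+\sin\theta\,\partial_r+\tanh r\cos\theta\,\partial_\theta .
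\]
It preserves the volume $\cosh r\,ds\,dr\,d\theta$ and the Clairaut integral $\cosh r\cos\theta$. The torus $\{r=0\}$ contains the closed orbits $\alpha_i^+=\{r=0,\theta=0\}$ and $\alpha_i^-=\{r=0,\theta=\pi\}$, and is transverse to $X$ elsewhere.

Fix a smooth function $\rho$ equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$. Put $\psi(r,\theta)=\rho(\cosh r\cos\theta)$ for $\theta\in[0,\pi]$ and $\psi(r,\theta)=1$ for $\theta\in[\pi,2\pi]$. Extend by $\psi(r,\theta+2\pi)=\psi(r,\theta)+1$. Then $\psi$ is smooth and $X\psi=0$. Hence
\[
\Psi_i(s,r,\theta)=(s+q_i\ell\,\psi(r,\theta),\,r,\,\theta)
\]
is a diffeomorphism of the $i$-th collar that preserves $X$ and the volume.

Cut $T^1S$ along the tori $\{r=0\}$ and add the missing half of the collar along each cut. Then glue the copy of the $i$-th collar attached to the side $r<0$ to the other copy by $\Psi_i$. We obtain a closed manifold $M$ with a volume-preserving flow $\varphi_t$ generated by $X$. The functions $r$ and $\theta$ agree in the two copies. We use the coordinate $s$ of the side $r<0$.

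Fix a smooth function $\chi$ equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Let $g\colon M\to M$ be the identity outside the collars, and on the $i$-th collar put
\[
g(s,r,\theta)=(s+n_i\ell\,\chi(r),\,r,\,\theta).
\]
Our map is $f=g\circ\varphi_1$. It is smooth and preserves the volume.

\begin{theorem}\label{t.examples}
If $\ell$ is small enough, then $f$ is partially hyperbolic, dynamically coherent and transitive.
\end{theorem}

We first check partial hyperbolicity. In the standard frame of $T^1S$, made of $X$ and the two horocyclic vector fields, the time-one map of the geodesic flow has derivative $\operatorname{diag}(1,e,e^{-1})$. Translations in $s$ preserve this frame. So the derivatives of $\Psi_i$ and $g$ in this frame are $\mathrm{Id}+O(\ell)$, with constants depending only on $q_i$, $n_i$, $\rho$ and $\chi$. Interpolating between the two frames on each collar gives a frame on $M$, which we declare orthonormal. In it,
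\[
Df=\operatorname{diag}(1,e,e^{-1})+O(\ell)
\]
at every point. By the cone criterion, $f$ is partially hyperbolic for small $\ell$, and $E^{\mathrm c}$ makes an angle $O(\ell)$ with $X$.

\subsection{Center arcs and collars}
A \emph{center arc} is any compact $C^1$ arc tangent to $E^{\mathrm c}$, oriented so that its direction is close to $X$.

The lifts to $\mt$ of the tori $\{r=0\}$ are called \emph{walls}, and their complementary components are called \emph{pieces}. The dual graph is a tree. For a wall $T$, let $C_T(t)$ be the subset $\{|r|\le t\}$ of its lifted collar.

For a piece $P$, let $P^+$ be the union of $P$ and the collars of its walls. There is a natural local diffeomorphism $P^+\to T^1\HH^2$ that sends $X$ to the geodesic vector field. It sends each wall $T$ of $P$ to the vectors based on a geodesic. Let $d_T\colon P^+\to\R$ be the distance from the base point to that geodesic. Then $C_T(t)=\{d_T\le t\}$ for $t<10$.

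By the shadowing lemma for the geodesic flow of $\HH^2$, we may take $\ell$ so small that the image of every center arc in $P^+$ stays, up to reparametrization, within $1/100$ of an orbit segment of that flow.

\begin{lemma}\label{l.convex}
A center arc with both endpoints in $C_T(4)$ lies in the interior of $C_T(5)$.
\end{lemma}

\begin{proof}
Among all counterexamples, for all walls, choose an arc $J$ whose length is within $1$ of the infimum. Passing to a subarc, assume that its interior misses $C_T(4)$. Then $J$ starts and ends in the same piece $P$ adjacent to $T$. Any point of $J$ outside $P$ lies on a subarc with both endpoints in another wall $T'$ of $P$. This subarc is shorter than $J$ by more than $1$, so it lies in $C_{T'}(5)$. Thus $J\subset P^+$.

The distance to a geodesic is convex along the shadowing geodesic. So $d_T\le4.02$ on $J$, a contradiction.
\end{proof}

On each collar put $u=\sin\theta+\tanh r$. A computation gives
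\[
Xu=u\,(1-\sin\theta\tanh r),
\]
and the second factor has a positive lower bound on the collar. So an orbit of $\varphi_t$ with $u>0$ leaves the collar on the side $r>0$, and one with $u<0$ leaves on the side $r<0$. On $\{u=0\}$ we have $Xr=-\tanh r$, and orbits converge to $\alpha_i^+$ or $\alpha_i^-$. Since $g$ preserves $r$ and $\theta$, the same holds for the orbits of $f$.

It follows that the stable set $\Ws(\alpha_i^\pm)$ for $f$ is the increasing union of the preimages of one of the two annuli that form $\{u=0,\ |r|<1\}$. It is an injectively immersed surface, saturated by stable leaves. The next lemma says that center arcs leave a collar on the same side as orbits do.

\begin{lemma}\label{l.barrier}
Along a center arc in $C_T(5)$, the function $u$ is everywhere positive, everywhere negative, or everywhere zero. A center arc that starts in $C_T(4)$ can first reach $\partial C_T(5)$ at $r=5$ only if $u>0$, and at $r=-5$ only if $u<0$.
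\end{lemma}

\begin{proof}
For the first assertion, it suffices to show that the zero set of $u$ is open in the arc. Let $u(z)=0$. The forward orbit of $\pi(z)$ converges to one of the circles $\alpha_i^\pm$. On a neighborhood $N$ of that circle we have $f=\varphi_1$, so $f$ preserves the Liouville $1$-form $\omega$ there. Since $\omega(X)=1$, the integral of $\omega$ over a center arc in $N$ is within a factor $2$ of its length. So the length of such an arc grows by at most a factor $4$ for as long as its iterates stay in $N$.

By induction, a short enough subarc around $\pi(z)$ has all its forward iterates in the collar, and all the late ones in $N$. Hence $u=0$ on this subarc.

At a first hit of $r=5$, the function $r$ has non-negative derivative along the arc. So $\sin\theta\ge-O(\ell)$ there, and $u>0$. The case $r=-5$ is symmetric.
\end{proof}

\subsection{Completeness of the stable manifold}
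Let $\mathcal S$ be the union of all the surfaces $\Ws(\alpha_i^\pm)$. The following is the main step.

\begin{proposition}\label{p.walls}
If a center arc $J$ ends at a point of $\mathcal S$, then it starts at a point of $\mathcal S$.
\end{proposition}

\begin{proof}
Suppose that the starting point is not in $\mathcal S$. Choose a lift $\wt g$ of $g$ and put $\ft=\wt g\circ\wt\varphi_1$. Lift $J$, and let $J_n$ be its image under $\ft^n$, running from $p_n$ to $y_n$. After replacing $J$ with an iterate, there are walls $T_n=\wt g^{\,n}(T_0)$ with $y_n\in C_{T_n}(1)$ and $u(y_n)=0$ for all $n\ge0$. We call $T_n$ the \emph{target}.

\smallskip
\emph{Step 1. If $p_n\in C_T(4)$ for a wall $T$, then $T\ne T_n$, and $T_n$ lies on the side of $T$ given by the sign of $u(p_n)$.}

We have $u(p_n)\ne0$, since $\pi(p_n)\notin\mathcal S$. If $J_n$ stayed in $C_T(5)$, we would have $T=T_n$, and $u(y_n)=0$ would contradict Lemma~\ref{l.barrier}. So $J_n$ leaves $C_T(5)$, and by that lemma it does so on the side given by the sign of $u(p_n)$. By Lemma~\ref{l.convex} it never returns to $C_T(4)$. Since it ends in $C_{T_n}(1)$, Step 1 follows.

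\smallskip
\emph{Step 2. The trajectory of $p_0$ crosses only finitely many walls.}

By the trajectory we mean the result of alternately flowing for time one and applying $\wt g$. The map $\wt g$ acts as an automorphism of the dual tree and carries the target along. So the combinatorial distance from the trajectory to the target changes only when a flow segment meets a wall $T$. In that case the segment starts at a point $p_n\in C_T(1)$, and it crosses $T$ transversally toward the side given by the sign of $u(p_n)$. By Step 1, each crossing decreases the distance by one.

\smallskip
\emph{Step 3. The trajectory cannot stay in one piece.}

By Step 2, after replacing $J$ with a later iterate, the trajectory meets no wall. Let $P$ be the piece containing $p_0$. Take now for $\wt g$ the lift that is the identity on $P$ outside the collars. This changes each $J_n$ and $T_n$ only by a deck transformation. This lift preserves each wall of $P$ and moves the points of $P$ by $O(\ell)$. So the trajectory stays in $P$. Moreover, the wall $T$ of $P$ that equals $T_n$ or separates $P$ from $T_n$ does not depend on $n$.

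Suppose that $d_T(p_n)>4$. The arc $J_n$ meets $C_T(1)$. By Lemma~\ref{l.convex}, applied to the other walls of $P$, it stays in $P^+$ until it first does so. The geodesic that shadows this initial subarc starts with $d_T>3.99$ and reaches $d_T\le1.01$. Its Clairaut integral relative to $T$ is therefore at most $\cosh1.01$ in absolute value. By convexity, $d_T$ decreases along it until $d_T=2$, and the rate is at least
\[
\sqrt{1-(\cosh 1.01/\cosh2)^2}>0.9 .
\]
Allowing for the shadowing error and for $\wt g$, we get $d_T(p_{n+1})\le d_T(p_n)-\frac12$.

Hence $p_n\in C_T(4)$ for some $n$. By Step 1, $T$ is not the target, and the sign of $u(p_n)$ is that of the side of $T$ opposite to $P$. So the trajectory leaves the collar on that side and crosses $T$. This contradiction proves the proposition.
\end{proof}

\begin{lemma}\label{l.complete}
The surface $W=\Ws(\alpha_1^+)$ is tangent to $E^{\mathrm c}\oplus E^{\mathrm s}$, complete, and dense in $M$.
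\end{lemma}

\begin{proof}
Let $J$ be a center arc through a point $x\in W$. The points of $J$ before $x$ lie in $\mathcal S$ by Proposition~\ref{p.walls}. So do the points after $x$: an iterate of $x$ lies in $\{u=0,\ |r|<1\}$, and by Lemma~\ref{l.barrier} a center arc that starts there stays in the collar and in $\{u=0\}$. By the same lemma, each of the disjoint sets $\Ws(\alpha_i^\pm)$ meets $J$ in an open subset. Hence $J\subset W$. By compactness, some iterate of $J$ lies in the annulus $\{u=0,\ |r|<1\}$ around $\alpha_1^+$.

By Peano's theorem, every $x\in W$ is the midpoint of a center arc $J$ of a given small length $2\varepsilon$. The union of the stable arcs of length $2\varepsilon$ centered on $J$ also has an iterate in that annulus. So it is a compact disk in the surface $W$, with $x$ in its interior. In particular $T_xW=E^{\mathrm c}\oplus E^{\mathrm s}$. The bundles are uniformly continuous and nearly orthogonal, so for a small $\varepsilon$ independent of $x$, the boundary of this disk is at distance at least $\varepsilon/2$ from $x$. Thus $W$ is complete.

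Suppose that $\overline W\ne M$, and take a small ball $B$ around a frontier point of $\overline W$. The unstable leaf of every point of $B$ meets one of the disks above. So the backward orbit of every point in the non-empty open set $B\smallsetminus\overline W$ converges to $\overline W$. This contradicts Poincar\'e recurrence.
\end{proof}

\subsection{Dynamical coherence}
The idea of building a foliation from a complete stable manifold of an invariant circle is due to Bonatti and Wilkinson \cite{BW}.

\begin{proof}[Proof of Theorem~\ref{t.examples}]
Work in a small chart $D\times(-1,1)$ in which $E^{\mathrm c}\oplus E^{\mathrm s}$ is nearly horizontal. By completeness, each point of $W$ near the middle of the chart lies on a graph over $D$ contained in $W$. Call these graphs \emph{plaques}. They are pairwise disjoint, because $W$ is injectively immersed. By density and the Arzel\`a--Ascoli theorem, every point near the middle of the chart lies on a limit of plaques. Such a limit is a $C^1$ graph tangent to $E^{\mathrm c}\oplus E^{\mathrm s}$, and it crosses no plaque.

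Suppose that two distinct limit graphs share a point. The open region between them meets two distinct plaques. Both plaques stay between the two graphs, so both contain the common point, which is impossible. The limit graphs are therefore disjoint, and they define a foliation tangent to $E^{\mathrm c}\oplus E^{\mathrm s}$. It is $f$-invariant because $W$ is.

The map $f^{-1}$ is conjugate by $g$ to $g^{-1}\circ\varphi_{-1}$. All of the above applies to this map, with $-X$ in place of $X$ and $\tanh r-\sin\theta$ in place of $u$. So $\Wu(\alpha_1^+)$ is dense, and there is an invariant foliation tangent to $E^{\mathrm c}\oplus E^{\mathrm u}$. Thus $f$ is dynamically coherent.

Finally, let $U$ and $V$ be non-empty open sets. By density, there are $z,z'\in\alpha_1^+$ such that the stable leaf of $z$ contains a point $x\in U$ and the unstable leaf of $z'$ meets $V$. Since $\ell$ is irrational, $f$ acts on $\alpha_1^+$ as an irrational rotation. So $f^{m_j}(x)\to z'$ for some $m_j\to\infty$. The corresponding iterates of an unstable arc in $U$ centered at $x$ accumulate on the whole unstable leaf of $z'$, and hence meet $V$. So $f$ is transitive.
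\end{proof}

\subsection{Proofs of Theorem~\ref{t.B} and Corollary~\ref{c.C}}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Apply Theorem~\ref{t.examples} to a single separating curve, with $q_1=q\ne0$ and $n_1=-q$. The manifold $M$ is a union of two circle bundles over surfaces of negative Euler characteristic. On the common torus, their fibers differ by $q$ times the class of $\alpha_1^+$. So $M$ is a graph manifold that is not Seifert-fibered. Its fundamental group is torsion-free, and its finite-index subgroups have trivial center. The first Betti number of $M$ is at least twice the genus of $S$, so we obtain infinitely many manifolds.

Define $G_t\colon M\to M$ outside the collar by rotating each unit vector through the angle $2\pi t$. On the collar put
\[
G_t(s,r,\theta)=\Bigl(s+q\ell\,\chi(r)\bigl[\psi(r,\theta)-\psi(r,\theta+2\pi t)\bigr],\ r,\ \theta+2\pi t\Bigr).
\]
For $r\le1$ this is the rotation of the fibers of the side $r<0$. For $r\ge2$ it preserves the coordinate $s+q\ell\psi$ of the other side, so it is the rotation of the fibers of that side. Hence $G_t$ is an isotopy. We have $G_0=\mathrm{id}$ and $G_1=g$, so $f$ is isotopic to the identity.

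Let $\ft$ be the lift given by the isotopy $G_t\circ\varphi_t$. It commutes with all deck transformations. In a lifted collar, $\theta$ is real-valued, and $\ft^m$ sends the line $c=\{r=0,\ \theta=0\}$ to the line $\{r=0,\ \theta=2\pi m\}$. By Lemma~\ref{l.barrier} and its version for $f^{-1}$, both functions $\tanh r\pm\sin\theta$ vanish along any center arc through a point of $c$. So every such arc lies in $c$.

Suppose that a lift of $f^m$, $m\ne0$, to a finite cover $M'$ is a discretized Anosov flow. The orbits of its flow are tangent to $E^{\mathrm c}$ \cite[Proposition G.2]{BFFP}, so $c$ is a lifted orbit. Moving along lifted orbits gives a lift $\delta\ft^m$, with $\delta\in\pi_1(M)$, that preserves $c$ and commutes with $\pi_1(M')$. Then $\delta$ commutes with $\pi_1(M')$. A non-zero power of $\delta$ lies in the center of $\pi_1(M')$, so $\delta=1$. This contradicts $\ft^m(c)\ne c$.
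\end{proof}

By Theorem~\ref{t.A}, these examples are double translations.

\begin{proof}[Proof of Corollary~\ref{c.C}]
Apply Theorem~\ref{t.examples} with all $q_i=0$. Then $M=T^1S$, and $g$ covers the product of the $n_i$-th powers of the Dehn twists along the $\alpha_i$. This proves the first assertion. By the Nielsen--Thurston classification, a mapping class with no pseudo-Anosov component has a non-zero power of this form. Conversely, a partially hyperbolic diffeomorphism of $T^1S$ whose induced mapping class has a pseudo-Anosov component is not dynamically coherent \cite{BFFP-inc}.
\end{proof}

\end{document}
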